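# Non-trivial communication complexity does not imply Tsirelson bounds for XOR games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perfect Popescu–Rohrlich boxes make communication complexity trivial, whereas quantum and almost quantum correlations do not. It has been open whether non-trivial communication complexity characterizes the almost quantum set. We show that it does not. We give a box with eight inputs per party that beats the quantum value of the XOR of three CHSH games. Even so, inner product needs linear two-way communication with unlimited copies of this box, wired arbitrarily. With more inputs, the ratio to the quantum bias is unbounded. More precisely, the least bias at which correlation boxes with $N$ settings on one side can trivialize communication complexity is $\Theta(1/\sqrt{\log N})$. The previous lower bound was $1/\sqrt N$. We also prove unconditionally that circuits of noisy AND and noiseless XOR gates cannot lower the CHSH collapse threshold to Tsirelson's bound.

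## 1. Introduction

### Previous results

Van Dam [1] showed that perfect nonlocal boxes let two parties compute every Boolean function with one bit of communication. Brassard et al. [2] extended this, with bounded error, to boxes that win the CHSH game with probability above $0.908\ldots$. Entanglement causes no such collapse [3]. This suggested non-trivial communication complexity as a principle that might explain the limits of quantum nonlocality.

More collapsing boxes have since been found [4, 5]. Shutty, Wootters and Hayden [6] constructed a game whose quantum value the principle does determine.

In the other direction, the best result I know is that of Navascués, Guryanova, Hoban and Acín [7]. They proved that the *almost quantum* set $\tilde Q$ has non-trivial one-way communication complexity. Here
$$Q\subsetneq\tilde Q\subseteq Q^1,$$
where $Q$ is the quantum set and $Q^1$ is the set of macroscopically local boxes [8]. Every box in $Q^1$ obeys the Tsirelson bound, that is, the quantum value, of every XOR game. Two questions remained.

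1. Does non-trivial communication complexity characterize $\tilde Q$? This is raised in [9, §4.3.1].
2. Does it at least imply the Tsirelson bounds of all XOR games?

We answer both in the negative.

### The model

A *correlation box* takes an input $x$ from Alice, in any finite set, and an input $y\in[N]$ from Bob. It returns signs $a,b\in\{\pm1\}$ with probability
$$P(a,b\mid x,y)=\frac{1+ab\,E(x,y)}4 .$$
The first party to use it receives a uniform sign. The second receives a sign with the appropriate conditional law. Let $\mathcal B(N,t)$ be the family of all such boxes with $|E(x,y)|\le t$ for all $x,y$.

In a *$c$-bit protocol*, the parties exchange at most $c$ bits, in any number of rounds, and Bob outputs an answer. They have shared and private randomness and any finite number of independent boxes, not necessarily identical.

Each party may use its side of each box once, at any time. The choice of box and of its input may depend on everything that party has seen. In particular, the parties may use the boxes in different, adaptively chosen orders.

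A family of boxes *collapses* communication complexity if there are constants $c$ and $\eta>0$ such that every Boolean function has a $c$-bit protocol that is correct with probability at least $1/2+\eta$ on every input.

### New results

For a sign matrix $f:U\times V\to\{\pm1\}$ with operator norm $\|f\|$, put
$$\sigma(f)=\frac{\|f\|}{\sqrt{|U||V|}}.$$

**Theorem 1.** Let $0<\delta<1$ and $t>0$ satisfy
$$t^2\le\frac{\delta}{2-\delta}\,N^{-\delta}.\tag{1}$$
Then every $c$-bit protocol with boxes from $\mathcal B(N,t)$ computes $f$ on a uniformly random input with probability at most
$$\tfrac12+2^{c-1}\sigma(f)^{\delta}.$$
In particular, computing the $n$-bit inner product modulo 2 with probability $1/2+\eta$ requires
$$c\ge \frac{\delta n}{2}-\log_2\frac1{2\eta}.$$

**Corollary 2.** The box
$$E(x,y)=0.355\,(-1)^{x\cdot y},\qquad x,y\in\{0,1\}^3,$$
exceeds the quantum value of the XOR of three CHSH games. It lies outside $Q^1$, and hence outside $\tilde Q$. It does not collapse communication complexity.

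Let $t^*(N)$ be the infimum of the $t$ for which $\mathcal B(N,t)$ collapses communication complexity. The earlier results give $t^*(N)\ge N^{-1/2}$, because all boxes of that bias are quantum. We determine $t^*(N)$ up to a constant factor.

**Theorem 3.** For $N\ge3$,
$$\frac1{\sqrt{2e\ln N}}\;\le\; t^*(N)\;\le\;(1+o(1))\sqrt{\frac{\pi}{2\log_2N}},$$
where $o(1)\to0$ as $N\to\infty$.

The lower bound is the new part. The upper bound is the majority construction of [2], applied to a larger box.

Our last result concerns the method of [2] for the CHSH box itself. That method runs a circuit of noiseless XOR gates and AND gates that fail with probability $\varepsilon$. It succeeds for $\varepsilon<1/6$. Tsirelson's bound corresponds to $\varepsilon=1/4$, where the noisy AND gate is a mixture of affine gates and the method fails.

Shutty, Wootters and Hayden [6] showed that $1/6$ is optimal *assuming a conjecture* that extends their bound for formulas to circuits. We give an unconditional bound below $1/4$.

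**Theorem 4.** Suppose $(1-2\varepsilon)^2\le1/3$, which holds for $0.2114\le\varepsilon\le1/2$. For every $\eta>0$ and all sufficiently large odd $n$, no circuit of noiseless XOR gates and $\varepsilon$-noisy AND gates computes the majority of $n$ bits with probability at least $1/2+\eta$ on every input. This holds with constants, unlimited fan-out and random choice of the circuit.

### The method

The starting point is Pippenger and McCann's analysis of cellular automata with fault rate $1/2-\xi$ [10]. They show that degree about $1/\xi^2$ is necessary and, up to a logarithm, sufficient to remember a bit. For sufficiency, majority voting on a tree amplifies a weak signal, because disjoint subtrees are independent. For necessity they use the Evans–Schulman principle [11]: each noisy component contracts information by the *square* of its bias, and branching must make up for that loss.

We establish the same balance for boxes, with $\log N$ in the role of the degree. The Evans–Schulman circuit bound does not apply directly, since the parties have unlimited noiseless local computation. We replace it with a weighted square-sum inequality for decision trees, Lemma 7.

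Its one-step form is a weighted version of Bonami's two-point inequality and of the 2-uniform convexity of $L^p$ [12, 13]. Hypercontractivity was applied to wirings, for a different purpose, by Beigi and Gohari [14]. The final step of our proof is the usual spectral bound on discrepancy.

## 2. Wirings without communication

Throughout Sections 2 and 3, put
$$\gamma=1-\delta,\qquad \lambda=\frac{\delta}{2-\delta}=\frac{\delta}{1+\gamma}.$$
Fix $m$ boxes from $\mathcal B(N,t)$. Write their correlators as $E_j=t\,e_j$, so that $|e_j|\le1$.

A *strategy* for one party is a decision tree. Each internal node names an unused box and an input to it, and has one child for each output sign. Every root-to-leaf path uses all $m$ boxes. Each leaf carries a value in $[-1,1]$.

The leaves of Alice's tree correspond bijectively to the output vectors $a\in\{\pm1\}^m$. Write $A(a)$ for the value at leaf $a$, and $x_j(a)$ for the input given to box $j$ on the path to it. Define $B(b)$ and $y_j(b)$ in the same way for Bob.

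The expected product of the two leaf values is
$$C=\mathbb E_{a,b}\Big[A(a)B(b)\prod_{j=1}^m\big(1+t\,a_jb_j\,e_j(x_j(a),y_j(b))\big)\Big].\tag{2}$$
Here and below, $a$ and $b$ under $\mathbb E$ or $\Pr$ are independent and uniform.

For $S\subseteq[m]$, write $a^S=\prod_{j\in S}a_j$ and $y_S=(y_j)_{j\in S}$. For $z\in[N]^S$, define
$$\begin{aligned}
\alpha(S,z)&=\mathbb E_a\Big[A(a)\,a^S\prod_{j\in S}e_j(x_j(a),z_j)\Big],\\
\beta(S,z)&=\mathbb E_b\big[B(b)\,b^S\,\mathbf 1\{y_S(b)=z\}\big],\\
\mu(S,z)&=\Pr_b\,[\,y_S(b)=z\,].
\end{aligned}$$
The array $\alpha$ does not depend on Bob's strategy, and $\beta,\mu$ do not depend on Alice's. Expanding the product in (2) gives
$$C=\sum_{S,z}t^{|S|}\,\alpha(S,z)\,\beta(S,z).\tag{3}$$

### Alice's side

**Lemma 5.** For every fixed $y\in[N]^m$,
$$\sum_S\alpha(S,y_S)^2\le1.$$

*Proof.* For $b\in\{\pm1\}^m$, let
$$F(b)=\sum_S\alpha(S,y_S)\,b^S=\sum_aA(a)\prod_j\frac{1+a_jb_j\,e_j(x_j(a),y_j)}2 .$$
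Walk down Alice's tree at random. At a node that gives input $x$ to box $j$, choose the output sign with mean $b_je_j(x,y_j)$. The product above is the probability of reaching leaf $a$. Hence $|F(b)|\le1$, and Parseval's identity gives the claim. ∎

### Bob's side

A quotient whose numerator and denominator both vanish is read as $0$.

**Lemma 6.** Let $\mu_+,\mu_-\ge0$ and $\beta_+,\beta_-\in\mathbb R$, with $\beta_\pm=0$ whenever $\mu_\pm=0$. Then
$$\frac{\left(\frac{\beta_++\beta_-}2\right)^2+\lambda\left(\frac{\beta_+-\beta_-}2\right)^2}{\left(\frac{\mu_++\mu_-}2\right)^{\gamma}}
\le\frac12\left(\frac{\beta_+^2}{\mu_+^\gamma}+\frac{\beta_-^2}{\mu_-^\gamma}\right).$$

*Proof.* The case $\mu_+=\mu_-=0$ is trivial. Otherwise, by scaling and symmetry, assume $\mu_\pm=1\pm s$ with $0\le s\le1$. Put $w_\pm=(1\pm s)^\gamma$ and write $\beta_\pm=\sqrt{w_\pm}\,d_\pm$, taking $d_-=0$ if $s=1$.

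Four times the difference between the right and left sides is the quadratic form
$$\big(2-(1+\lambda)w_+\big)d_+^2+\big(2-(1+\lambda)w_-\big)d_-^2-2(1-\lambda)\sqrt{w_+w_-}\;d_+d_-.$$
It suffices to show that its trace and determinant are nonnegative.

By concavity, $w_++w_-\le2$. Since $\lambda\le1$, the trace $4-(1+\lambda)(w_++w_-)$ is nonnegative.

Since $1+\lambda=2/(1+\gamma)$, the determinant is
$$4-2(1+\lambda)(w_++w_-)+4\lambda w_+w_-=\frac{4}{1+\gamma}\,\varphi(s),$$
where
$$\varphi(s)=1+\gamma-(1+s)^\gamma-(1-s)^\gamma+\delta(1-s^2)^\gamma .$$
We have $\varphi(0)=0$, and for $0\le s<1$,
$$\varphi'(s)=\gamma(1-s^2)^{-\delta}\big[(1+s)^\delta-(1-s)^\delta-2\delta s\big].$$
The bracket vanishes at $s=0$. Its derivative is
$$\delta\big[(1+s)^{-\gamma}+(1-s)^{-\gamma}-2\big],$$
which is nonnegative by convexity of $x\mapsto x^{-\gamma}$. So $\varphi'\ge0$ on $[0,1)$, and by continuity $\varphi\ge0$ on $[0,1]$. ∎

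**Lemma 7.** Every strategy for Bob satisfies
$$\sum_{S,z}\lambda^{|S|}\,\frac{\beta(S,z)^2}{\mu(S,z)^\gamma}\le1.\tag{4}$$

*Proof.* Since $|\beta|\le\mu$, every term is defined. We use induction on $m$. For $m=0$, the sum is the square of the single leaf value.

Suppose the root gives input $y_0$ to box $j$. Its two subtrees are strategies on the other $m-1$ boxes. Let $\beta_\pm,\mu_\pm$ be their arrays.

Take $S\not\ni j$ and $z\in[N]^S$. Let $S'=S\cup\{j\}$, and let $z'$ extend $z$ by $z'_j=y_0$. Conditioning on $b_j$ gives
$$\beta(S,z)=\frac{\beta_+(S,z)+\beta_-(S,z)}2,\qquad
\beta(S',z')=\frac{\beta_+(S,z)-\beta_-(S,z)}2,$$
$$\mu(S,z)=\mu(S',z')=\frac{\mu_+(S,z)+\mu_-(S,z)}2 .$$
Terms of (4) that assign box $j$ an input other than $y_0$ vanish.

Apply Lemma 6 to each pair of terms $(S,z)$, $(S',z')$, multiply by $\lambda^{|S|}$, and sum. This bounds the sum for the whole tree by the average of the sums for the two subtrees. By induction, that average is at most $1$. ∎

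### Combining the two sides

**Proposition 8.** Assume (1). Give Alice a strategy for each $u\in U$ and Bob a strategy for each $v\in V$. Let $C(u,v)$ be the corresponding value of (2). Then, for independent uniform $u$ and $v$,
$$\big|\mathbb E_{u,v}\,f(u,v)\,C(u,v)\big|\le\sigma(f)^\delta .$$

*Proof.* Let $\alpha_u,\beta_v,\mu_v$ be the arrays of these strategies. Define
$$Z_v(S,z)=\mathbb E_u\,f(u,v)\,\alpha_u(S,z),$$
and
$$M_v=\sum_{S,z}\mu_v(S,z)\,Z_v(S,z)^2,\qquad
R_v=\sum_{S,z}N^{-|S|}\,Z_v(S,z)^2 .$$

*Step 1: $M_v\le1$.* For each fixed $y\in[N]^m$, Jensen's inequality and Lemma 5 give
$$\sum_SZ_v(S,y_S)^2\le\mathbb E_u\sum_S\alpha_u(S,y_S)^2\le1.$$
Now take $y=y(b)$, the vector of inputs used by Bob's strategy for $v$, and average over uniform $b$. The left side averages to $M_v$.

*Step 2: $\mathbb E_vR_v\le\sigma(f)^2$.* For each $(S,z)$, the definition of the operator norm gives
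$$\mathbb E_v\,Z_v(S,z)^2\le\sigma(f)^2\,\mathbb E_u\,\alpha_u(S,z)^2 .$$
Multiply by $N^{-|S|}$ and sum. Averaging Lemma 5 over uniform $y$ shows that $\sum_{S,z}N^{-|S|}\alpha_u(S,z)^2\le1$ for every $u$. The claim follows.

*Step 3: interpolation.* For fixed $v$,
$$\begin{aligned}
\big|\mathbb E_uf(u,v)C(u,v)\big|^2
&=\Big|\sum_{S,z}t^{|S|}Z_v\,\beta_v\Big|^2
&&\text{by (3)}\\
&\le\sum_{S,z}(t^2/\lambda)^{|S|}\,\mu_v^\gamma\,Z_v^2
&&\text{by Cauchy–Schwarz and (4)}\\
&\le\sum_{S,z}\big(\mu_vZ_v^2\big)^\gamma\big(N^{-|S|}Z_v^2\big)^\delta
&&\text{by (1) and }\gamma+\delta=1\\
&\le M_v^\gamma\,R_v^\delta
&&\text{by Hölder}\\
&\le R_v^\delta
&&\text{by Step 1.}
\end{aligned}$$
Take square roots and average over $v$. By concavity and Step 2,
$$\mathbb E_vR_v^{\delta/2}\le(\mathbb E_vR_v)^{\delta/2}\le\sigma(f)^\delta.\qquad∎$$

## 3. Proof of Theorem 1

By averaging, fix all shared and private coins. The messages then follow a binary protocol tree with at most $2^c$ leaves, which we call transcripts.

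After the protocol ends, let each party use its remaining boxes with a default input. This does not affect the answer. The output vectors $(a,b)$ now determine the whole execution. By the chain rule, the probability of $(a,b)$ is
$$\prod_j\frac{1+a_jb_jE_j(x_j,y_j)}4,\tag{5}$$
where $x_j,y_j$ are the inputs used in that execution.

For each transcript $\tau$ and input $u$, define a strategy for Alice as follows. She runs the protocol, pretending that Bob's messages are those in $\tau$. If one of her own messages would differ from $\tau$, she uses the remaining boxes with default inputs and takes the value $0$. Otherwise she takes the value $1$.

Define Bob's strategy for $(\tau,v)$ in the same way, except that his nonzero value is his answer in $\{\pm1\}$. Let $C_\tau(u,v)$ be the value of (2) for these two strategies.

For fixed $(a,b)$, induction on the messages shows that both values are nonzero exactly when the execution has transcript $\tau$. In that case the two strategies use the same box inputs as the execution. Comparing (2) and (5), we get
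$$\mathbb E[\text{answer}\mid u,v]=\sum_\tau C_\tau(u,v).$$
Proposition 8 now gives
$$2\Pr[\text{answer}=f(u,v)]-1=\sum_\tau\mathbb E_{u,v}f(u,v)C_\tau(u,v)\le2^c\sigma(f)^\delta .$$

Finally, the matrix $(-1)^{u\cdot v}$ on $n$-bit strings has orthogonal rows. So $\sigma=2^{-n/2}$ for inner product, which gives the stated bound on $c$. ∎

## 4. The threshold: proof of Theorem 3

**Lower bound.** Take $\delta=1/\ln N$, which lies in $(0,1)$ for $N\ge3$. The right side of (1) equals $1/(e(2\ln N-1))$. Theorem 1 therefore applies to
$$t_N=\frac1{\sqrt{2e\ln N}},$$
and so $t^*(N)\ge t_N$.

**Upper bound.** Let $k$ be the largest odd integer with $2^k\le N$. Use the box
$$E(x,y)=t\cdot\operatorname{maj}(x_1y_1,\dots,x_ky_k),\qquad x,y\in\{\pm1\}^k .$$
After duplicating inputs if necessary, it belongs to $\mathcal B(N,t)$.

Call a sign *shared* if it is the product of a sign held by Alice and a sign held by Bob. Suppose the parties feed their parts of $k$ independent shared signs, each of mean $r$, into one box. They obtain a shared sign of mean
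$$\psi(r)=t\,\mathbb E\operatorname{maj}(s_1,\dots,s_k),$$
where the $s_i$ are independent signs of mean $r$. The polynomial $\psi$ is odd and increasing on $[-1,1]$. Also $\psi'(0)=t\,g_k$, where
$$g_k=k\binom{k-1}{(k-1)/2}2^{-(k-1)}=(1+o(1))\sqrt{2k/\pi}.$$

Suppose $tg_k>1$. Then there are $\kappa,r_0>0$ with $\psi(r)\ge(1+\kappa)r$ on $[0,r_0]$. By monotonicity,
$$\psi(r)\ge\min\{(1+\kappa)r,\;r_0\}\qquad(0\le r\le1).\tag{6}$$

For any $f$, the parties can create a shared sign of mean $f(u,v)/|V|$, as in [2]. They draw a public uniform $v'\in V$. Alice takes $f(u,v')$. Bob takes $+1$ if $v'=v$, and a private uniform sign otherwise.

Place independent copies of this shared sign at the leaves of a complete $k$-ary tree, and use a fresh box at each internal node. As in [10], the children of a node are independent, so each level applies $\psi$ to the mean. By (6), for a sufficiently deep tree the sign at the root equals $f(u,v)$ with probability at least $(1+r_0)/2$. Alice sends her part of it to Bob.

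Since $r_0$ does not depend on $f$, this is a collapse. Hence $t^*(N)\le1/g_k$ for $k\ge3$, and $k=(1+o(1))\log_2N$. ∎

## 5. Non-collapsing boxes beyond the Tsirelson bounds

The correlators of a box in $Q^1$ have the form $E(x,y)=\langle p_x,q_y\rangle$ for unit vectors $p_x,q_y$ [7, 8]. Consider the XOR game with sign matrix $g$ and uniform questions. Every such box has bias
$$\mathbb E_{x,y}\,g(x,y)\langle p_x,q_y\rangle\le\sigma(g).\tag{7}$$
This follows by applying the operator norm bound in each coordinate and then Cauchy–Schwarz.

The box $E=tg$ has bias $t$ in this game. So whenever $t>\sigma(g)$, it exceeds the quantum value and lies outside $Q^1$.

**Proof of Corollary 2.** Let $g(x,y)=(-1)^{x\cdot y}$ on three-bit strings. Then $N=8$ and $\sigma(g)^2=1/8$. For $t=0.355$,
$$\tfrac18<t^2=0.126025<\tfrac23\cdot8^{-4/5}=0.1263\ldots$$
The first inequality shows that the box violates (7). The second is (1) with $\delta=4/5$. By Theorem 1, inner product with constant advantage needs $0.4n-O(1)$ bits. ∎

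There are three further consequences.

**Unbounded violations.** For $N=2^k\ge4$ and $g(x,y)=(-1)^{x\cdot y}$, the non-collapsing box $t_Ng$ exceeds the quantum bias by a factor of at least
$$\sqrt{\frac{N}{2e\ln N}}.$$
A uniformly random $N\times N$ sign matrix has operator norm $O(\sqrt N)$ with probability tending to $1$. So a gap of the same order holds for almost every XOR game with uniform questions.

**An advantage for nonlocal computation.** Linden, Popescu, Short and Winter [15] proposed the principle that no correlations outperform classical ones at producing XOR shares of a function of $x\oplus y$.

Take $z=x\oplus y\in\{0,1\}^4$ and $g=(-1)^{z_1z_2+z_3z_4}$. This $16\times16$ matrix has orthogonal rows, so classical and quantum biases are at most $1/4$. With $\delta=1/2$, condition (1) permits $t=1/\sqrt{12}>1/4$. Thus non-trivial communication complexity does not imply their principle.

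**Large violations of information causality.** Information causality [16] implies non-trivial communication complexity [17]. A failure of the converse already follows from [7] and the recently announced violation of information causality by almost quantum correlations [18]. Our boxes show that the failure can be nearly as large as possible.

Take $E(x,y)=t_Nx_y$, where Alice's data $x\in\{\pm1\}^N$ are uniform. Alice sends the single bit $a$, and Bob guesses $x_y$ to be $ab$. With $h$ the binary entropy,
$$\sum_{i=1}^NI(x_i;ab\mid y=i)=N\Big(1-h\big(\tfrac{1+t_N}2\big)\Big)\ge\frac{Nt_N^2}{2\ln2}=\Omega\Big(\frac N{\log N}\Big).$$
Information causality bounds this sum by $1$, and its largest possible value is $N$.

## 6. Noisy AND and noiseless XOR: proof of Theorem 4

Each AND gate has its output flipped independently with probability $\varepsilon$. Put $\theta=1-2\varepsilon$. Information is measured in bits.

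We use the signal decay theorem of Evans and Schulman [11], applied conditionally. If $W$ is a bit, and $e$ is a Bernoulli($\varepsilon$) bit independent of $(X,W,R)$, then
$$I(X;W\oplus e\mid R)\le\theta^2\,I(X;W\mid R).\tag{8}$$

Let $X$ be a uniform bit. Obtain the circuit inputs $z_1,\dots,z_n$ by flipping copies of $X$ independently with probability $p<1/2$. Put $K=1-h(p)$.

Let $w_1,w_2,\dots$ be the outputs of the AND gates in topological order. Every wire is an affine form over $\mathbb F_2$ in the $z_i$ and $w_j$. The inputs to the $j$-th AND gate involve only the $z_i$ and $w_1,\dots,w_{j-1}$.

**Claim.** Every list $L$ of $r$ affine forms in $z_1,\dots,z_n,w_1,\dots,w_j$ satisfies $I(X;L)\le rK$.

*Proof.* We use induction on $j$, for all $r$ at once. Invertible affine changes of the list do not alter $I(X;L)$.

Let $j=0$. Discard constants and linearly dependent forms, which can only decrease $r$. By row reduction, assume each form contains a pivot variable that occurs in no other form. Given $X$ and the non-pivot variables, the forms are independent bits of entropy $h(p)$. So $H(L\mid X)\ge rh(p)$, while $H(L)\le r$. This gives $I(X;L)\le rK$.

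Now let $j\ge1$. If $w_j$ does not occur in $L$, the induction hypothesis applies. Otherwise, row reduction brings the list to the form $(L',\,w_j\oplus\chi)$. Here $L'$ has $r-1$ forms, and neither $L'$ nor $\chi$ contains $w_j$.

Write $w_j=(\ell_1\wedge\ell_2)\oplus e$, where $\ell_1,\ell_2$ are the gate's inputs and $e$ is its noise. The chain rule, (8), data processing and the induction hypothesis give
$$\begin{aligned}
I(X;L)&=I(X;L')+I(X;w_j\oplus\chi\mid L')\\
&\le I(X;L')+\theta^2\,I(X;\ell_1,\ell_2,\chi\mid L')\\
&=(1-\theta^2)\,I(X;L')+\theta^2\,I(X;L',\ell_1,\ell_2,\chi)\\
&\le\big[(1-\theta^2)(r-1)+\theta^2(r+2)\big]K\\
&=(r-1+3\theta^2)K\;\le\;rK .
\end{aligned}$$
This proves the claim. ∎

The output of the circuit is a single form, so it carries at most $1-h(p)$ bits about $X$. By Fano's inequality, it equals $X$ with probability at most $1-p$. The same bound holds for a randomly chosen circuit, by averaging.

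We may assume $\eta\le1/2$. Take $p=1/2-\eta/4$. For large $n$, the majority of the inputs equals $X$ with probability at least $1-\eta/2$. A circuit that computes majority with probability at least $1/2+\eta$ on every input would then output $X$ with probability at least $1/2+\eta/2>1-p$. This contradiction proves Theorem 4. ∎

In [2], two CHSH boxes with winning probability $\omega$ implement an AND gate with $\theta=(2\omega-1)^2$. By Theorem 4, circuits of these gates and XOR gates cannot compute reliably when
$$\frac12\le\omega\le\frac{1+3^{-1/4}}2=0.8799\ldots$$
This range extends strictly beyond Tsirelson's value $0.8535\ldots$.

## 7. What is not proved

Condition (1) allows $t>N^{-1/2}$ only when $N\ge8$. So Theorem 1 does not decide whether the two-input isotropic CHSH box collapses communication complexity for $0.8535\ldots<\omega\le0.908\ldots$. For that box, Theorem 4 excludes only the AND/XOR circuit method, and only on part of the interval.

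The protocols in Theorem 1 use boxes and classical resources. We do not treat these boxes combined with unlimited noiseless entanglement.
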